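\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}

\def\O{\mathcal{O}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\L{\mathcal{L}}
\def\C{\mathbb{C}}
\def\id{\mathrm{id}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Injectivity without amenability]
{Injectivity without amenability for discrete quantum groups\\
An application of Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A discrete group, or a discrete Kac algebra, is amenable if and only if its von Neumann algebra is injective. Whether this holds for all discrete quantum groups has been a long-standing question. We show that it does not. Reflecting $SU_q(3)$ through a suitable Galois object, we obtain compact matrix quantum groups whose von Neumann algebra is injective, and whose discrete dual is not amenable, is not weakly amenable, and does not have the Haagerup property. So none of these three properties can be read from the von Neumann algebra, and none is invariant under Morita equivalence. Every compact matrix quantum group is a quantum subgroup of one of these examples.
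\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The amenability of a discrete group is equivalent to the injectivity of its von Neumann algebra. Amenable Kac algebras were studied by M. Enock and J.-M. Schwartz \cite{ES}, and Z.-J. Ruan proved in 1996 that this equivalence remains true for discrete Kac algebras \cite{R}.

\subsection{}
Let now $G$ be any compact quantum group, and $\widehat G$ its discrete dual. Then $\widehat G$ is amenable if and only if $G$ is coamenable \cite{T}, and in that case $L^\infty(G)$ is injective \cite{BT}. Ruan's proof of the converse needs the Haar state to be a trace, and the following question remained open (see \cite{SV}, \cite{Br}):
\begin{center}
\emph{If $L^\infty(G)$ is injective, is $\widehat G$ amenable?}
\end{center}
Positive answers are known when injectivity is strengthened by a compatibility condition with the quantum group structure (\cite{T}, \cite{SV}, \cite{CN}).

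\subsection{}
The situation is the same for weaker approximation properties. If $\widehat G$ is weakly amenable, $L^\infty(G)$ has the weak$^*$ completely bounded approximation property. If $\widehat G$ has the Haagerup property, so has $L^\infty(G)$. In the Kac case, the converses are due respectively to J. Kraus and Z.-J. Ruan \cite{KR}, and to M. Daws, P. Fima, A. Skalski and S. White \cite{DFSW}. To our knowledge, both were open in general; we refer to the survey \cite{Br}.

\subsection{}
J. Bichon, A. De Rijdt and S. Vaes \cite{BDRV} showed that monoidal equivalences of compact quantum groups are implemented by Galois objects. K. De Commer \cite{DC} extended this to locally compact quantum groups, reflecting a quantum group through a Galois object to get a new one. M. Enock \cite{E} carried the construction over to measured quantum groupoids, and named the resulting relation Morita equivalence; we keep his terminology. This relation does not preserve coamenability. It does preserve the \emph{central} versions of weak amenability and of the Haagerup property of the dual (\cite{F}, \cite{DFY}), and this is how these properties were obtained for the free quantum groups which are not of Kac type.

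\subsection{}
\label{main}
Here we use reflection to answer the three questions above in the negative. Let $N\geq 4$ be even, let $F\in GL_N(\C)$ satisfy $F\bar F=-1$, and define $q\in(0,1)$ by $q+q^{-1}=\Tr(F^*F)$. Our main result is the following.

\medskip
\noindent{\bf Theorem.} {\it There is a compact matrix quantum group $G_F$, Morita equivalent to $SU_q(3)$, such that:
\newline
(i) the von Neumann algebra $L^\infty(G_F)$ is injective;
\newline
(ii) $\widehat{G_F}$ is not amenable;
\newline
(iii) $\widehat{G_F}$ does not have the Haagerup property;
\newline
(iv) $\widehat{G_F}$ is not weakly amenable.
\newline
Moreover, every compact matrix quantum group is a quantum subgroup of some $G_F$.}

\medskip
We also prove a general result in the positive direction. If the reduced C$^*$-algebra of a compact quantum group $G$ has a tracial state, then injectivity of $L^\infty(G)$ and weak amenability of $\widehat G$ together imply that $\widehat G$ is amenable (\ref{positive}).

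\subsection{}
The following analogy led to the example; it plays no role in the proofs. The dual of $SU_q(3)$ resembles a Borel subgroup of $SL_3(\C)$, and the dual of $G_F$ resembles the stabilizer of a point of the projective plane. This stabilizer contains $SL_2(\C)\ltimes\C^2$, and so has none of the three properties. However, it acts amenably on the complement of its fixed point, because the stabilizer of two distinct points is solvable. The von Neumann algebra sees only this complement.

\subsection{}
Several ingredients are borrowed. The fibre functor defining $G_F$ is a restriction functor followed by a functor of \cite{BDRV}; its algebraic counterpart is the gluing of Hecke symmetries of D. Gurevich \cite{G}. Our description of $L^\infty(G_F)$ is modelled on the description of $SU_q(3)$ by a reduced word in the Weyl group (\cite{VS}, \cite{RY}). The proof of (iv) adapts an argument which N. Ozawa gave for groups \cite{O}.

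The analogous question for nuclearity of the reduced C$^*$-algebra is not settled here (see \ref{Kac}).

\subsection{}
Here is the plan of the article.
\newline
Chapter \ref{pre} fixes the notations and gives proofs of two known lemmas.
\newline
In chapter \ref{reflect}, we construct $G_F$, compute its von Neumann algebra, and obtain (i) and (ii).
\newline
In chapter \ref{Haagerup}, we prove a spectral gap, which gives (iii).
\newline
In chapter \ref{weak}, we show that weak amenability produces invariant states, and deduce (iv) and the positive result.
\newline
Chapter \ref{examples} contains the last assertion of the theorem, with examples and consequences.

\section{Preliminaries}
\label{pre}
Our general reference is \cite{NT}. Representations of compact quantum groups are finite-dimensional and unitary. For a matrix $x=(x_{ij})$ over a $*$-algebra, we write $\bar x=(x_{ij}^*)$.

\subsection{Compact quantum groups}
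\label{CQG}
To a compact quantum group $G$ are attached its Hopf $*$-algebra $\O(G)$, its reduced C$^*$-algebra $C_r(G)$ and its von Neumann algebra $L^\infty(G)$. The coproduct, counit and Haar state are denoted by $\Delta$, $\eps$ and $h$. For any representation $u$, there are an orthonormal basis and numbers $\lambda_i>0$ such that
\begin{equation}
\label{conj}
\sum_i\lambda_i\,u_{ij}u_{ik}^*=\lambda_j\delta_{jk}.
\end{equation}
We call \emph{diagonal coefficient} an element $\eta^*u\eta$ of $\O(G)$, where $u$ is a representation and $\eta$ a unit vector of its space. Diagonal coefficients span $\O(G)$, are stable under products, and have counit $1$. A quantum subgroup $L$ of $G$ is given by a surjective morphism of Hopf $*$-algebras $r:\O(G)\to\O(L)$.

We shall use several times the following consequence of the uniqueness of the GNS construction. Let $j$ be a unital $*$-homomorphism from $\O(G)$ into a von Neumann algebra with a faithful normal state $\psi$, such that $\psi\circ j=h$. Then $j$ extends to an isomorphism from $L^\infty(G)$ onto $j(\O(G))''$.

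\subsection{Approximation properties (\cite{T}, \cite{DFSW}, \cite{KR}, \cite{Br})}
\label{approx}
For a linear form $\omega$ on $\O(G)$ and a representation $u$, write $\hat\omega(u)=(\id\otimes\omega)(u)$. We say that $\omega$ \emph{vanishes at infinity} if $\|\hat\omega(u)\|$ tends to $0$ at infinity on the set of classes of irreducible representations.

Let $\F(G)$ be the space of forms for which $\hat\omega(u)=0$ outside a finite set of classes. These are the forms $h(\cdot\,a)$ with $a\in\O(G)$, so they are normal on $L^\infty(G)$. The space $\F(G)$ is stable under taking adjoints, and under $\omega\mapsto\omega(a\cdot b)$ for $a,b\in\O(G)$. For $\omega\in\F(G)$, the map $(\omega\otimes\id)\Delta$ sends $L^\infty(G)$ into a finite-dimensional subspace of $\O(G)$.

Limits of forms are taken pointwise on $\O(G)$. The discrete quantum group $\widehat G$:
\newline
(i) is amenable if and only if $\eps$ is bounded on $C_r(G)$, that is, $G$ is coamenable;
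\newline
(ii) has the Haagerup property if and only if $\eps$ is a limit of states vanishing at infinity;
\newline
(iii) is weakly amenable if and only if $\eps$ is the limit of a net $(\omega_n)$ in $\F(G)$ such that $\sup_n\|(\omega_n\otimes\id)\Delta\|_{cb}<\infty$.

Amenability implies the two other properties. The quantum groups $SU_q(n)$ are coamenable (\cite{NT}, 2.7).

\subsection{Fibre functors and linking quantum groupoids (\cite{BDRV}, \cite{NT} 2.3)}
\label{link}
Let $K$ be a compact quantum group, and $E$, $E'$ two unitary fibre functors on $\Rep K$. Let $A$ be a unital $*$-algebra. A \emph{multiplicative family} from $E'$ to $E$ over $A$ is a family of unitaries
\[x^V\in\L(E'(V),E(V))\otimes A\qquad(V\in\Rep K),\]
natural in $V$, such that $x^{\mathbf 1}=1$ and $x^{V\otimes W}=x^V_{13}x^W_{23}$. The tensor structures of $E$ and $E'$ are omitted from the notation.

There is a $*$-algebra $\O(E,E')$ carrying a multiplicative family whose coefficients, for $V$ running through the classes of irreducible representations, form a basis. Consequently, every multiplicative family over $A$ is the image of this one by a unique $*$-homomorphism $\O(E,E')\to A$.

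The \emph{canonical state} of $\O(E,E')$ is the unital form which vanishes on the coefficients of the non-trivial irreducible representations. It is faithful, and extends to a faithful normal state on the von Neumann algebra $L^\infty(E,E')$ generated in its GNS representation.

We have $\O(E,E)=\O(G)$ for a compact quantum group $G$ monoidally equivalent to $K$. The $x^V$ are then the representations of $G$, and the canonical state is the Haar state. If $E_0$ is the forgetful functor, $L^\infty(E,E_0)$ is a Galois object for $K$. In the language of \cite{DC} and \cite{E}, $G$ is the reflection of $K$ through this object, and the linking quantum groupoid, of basis $\C^2$, is
\[L^\infty(G)\oplus L^\infty(E,E_0)\oplus L^\infty(E_0,E)\oplus L^\infty(K).\]

\subsection{The quantum groups $SU_q(2)$ and $O_F^+$ (\cite{BDRV} 5, \cite{NT} 2.5)}
\label{OF}
We fix from now on $N$, $F$ and $q$ as in \ref{main}. The algebra $\O(O_F^+)$ is the universal $*$-algebra generated by the entries of a unitary matrix $v$ of size $N$ such that $vF=F\bar v$. Replacing $F$ by $gFg^t$, with $g$ unitary, does not change this quantum group, so we may suppose that $F^*F$ is diagonal. In the same way, $SU_q(2)$ is defined by the matrix
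\[F_q=\begin{pmatrix}0&q^{1/2}\\-q^{-1/2}&0\end{pmatrix}.\]
We write $y$ for its fundamental representation, and $E_0$ for its forgetful functor.

There is a unitary fibre functor $E_F$ on $\Rep SU_q(2)$ such that $E_F(y)=\C^N$ and $\O(E_F,E_F)=\O(O_F^+)$. Put
\[X=L^\infty(E_F,E_0),\qquad \tilde X=L^\infty(E_0,E_F).\]
Let $(x^V)$, $(\tilde x^V)$ be their multiplicative families, and $\psi$, $\tilde\psi$ their canonical states. The algebra $X$ is generated by the entries of the $N\times2$ unitary $x=x^y$, and $\tilde X$ by the entries of the $2\times N$ unitary $\tilde x=\tilde x^y$. These matrices satisfy $xF_q=F\bar x$ and $\tilde xF=F_q\overline{\tilde x}$. In particular,
\begin{equation}
\label{columns}
x_{i1}\in\operatorname{span}_l\{x_{l2}^*\},\qquad
\tilde x_{1i}\in\operatorname{span}_l\{\tilde x_{2l}^*\},
\end{equation}
and the equality $x^*x=1$ gives
\begin{equation}
\label{conjx}
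\sum_i(F^*F)_{ii}\,x_{ij}x_{ik}^*=(F_q^*F_q)_{jj}\,\delta_{jk}.
\end{equation}
The next lemma is a particular case of \cite{DLRZ}.

\subsubsection{Lemma}
\label{leminj}
{\it The von Neumann algebras $X$ and $\tilde X$ are injective.}

\begin{proof}
Let $A$ be the norm closure of $\O(E_F,E_0)$ in $X$. The multiplicative family $x^V_{12}V_{13}$ defines a $*$-homomorphism $\delta$ on $\O(E_F,E_0)$ such that $(\psi\otimes h)\delta=\psi$. It therefore extends to $\delta:A\to A\otimes C_r(SU_q(2))$.

The counit is a state on $C_r(SU_q(2))$. So it is a weak$^*$ limit of convex combinations $\theta_n$ of vector states $h(a^*\cdot a)$, with $a\in\O(SU_q(2))$. As $\theta_n\in\F(SU_q(2))$, the unital completely positive maps $(\id\otimes\theta_n)\delta$ have finite rank, and they converge pointwise in norm to the identity of $A$. Hence $A$ is nuclear and $X=A''$ is injective. The proof for $\tilde X$ is symmetric.
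\end{proof}

\subsection{The quantum group $SU_q(3)$ (\cite{VS})}
\label{SU3}
Define two operators on $\ell^2=\ell^2(\mathbb N)$ by
\[\alpha e_k=(1-q^{2k})^{1/2}e_{k-1},\qquad\gamma e_k=q^ke_k\qquad(k\geq0).\]
Then $\alpha^*\alpha=1-\gamma^2$ and $\alpha\alpha^*=1-q^2\gamma^2$, and $\alpha$ generates $\L(\ell^2)$ as a von Neumann algebra. Let $\varphi$ be the faithful normal state $(1-q^4)\Tr(\gamma^4\,\cdot)$ of $\L(\ell^2)$.

Let $U$ be the fundamental representation of $SU_q(3)$. The formulas $U\mapsto y\oplus1$ and $U\mapsto1\oplus y$ define two copies of $SU_q(2)$ inside $SU_q(3)$. We write
\[\Res:\Rep SU_q(3)\to\Rep SU_q(2)\]
for the restriction to the \emph{first} copy. The \emph{second} copy provides a $*$-representation $\pi$ of $\O(SU_q(3))$ on $\ell^2$, with
\[(\id\otimes\pi)(U)=\begin{pmatrix}1&0&0\\0&\alpha&-q\gamma\\0&\gamma&\alpha^*\end{pmatrix}.\]

We call \emph{spherical} the fixed vectors of $\Res V$, and identify them with the morphisms $\mathbf 1\to\Res V$. The coefficients $s^*Vt$, with $s$ and $t$ spherical, span the $*$-subalgebra $\D$ of $\O(SU_q(3))$ made of the elements invariant on both sides under the first copy. It contains $d=U_{33}$.

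The fusion and branching rules of $SU_q(3)$ are those of $SU(3)$. So the irreducible representation $V_{m,n}$ of highest weight $(m,n)$ has exactly one line of spherical vectors. The corresponding diagonal coefficients $z_{m,n}$ form a basis of $\D$. Comparing counits, we see that $d=z_{1,0}$ and $d^*=z_{0,1}$. The next lemma is essentially contained in \cite{VS}.

\subsubsection{Lemma}
\label{lemHaar}
{\it The Haar state of $SU_q(3)$ coincides with $\varphi\circ\pi$ on $\D$.}

\begin{proof}
A tensor product of at most $k$ copies of $U$ and of its conjugate contains only representations $V_{m,n}$ with $m+n\leq k$. So the elements $d^md^{*n}$ with $m+n\leq k$ lie in the span of the $z_{m,n}$ with $m+n\leq k$.

The operator $\pi(d^md^{*n})=\alpha^{*m}\alpha^n$ shifts the indices by $m-n$, and kills $e_j$ exactly when $j<n$. These operators are therefore linearly independent. Counting dimensions, we find that the $d^md^{*n}$ form a basis of $\D$, and that $\pi$ is injective on $\D$. Hence $d^*d=q^2dd^*+1-q^2$ and, by induction,
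\[d^{*n}d=q^{2n}dd^{*n}+(1-q^{2n})d^{*(n-1)},\]
where the last term is absent if $n=0$.

The modular group of $h$ multiplies $U_{jk}$ by $(\rho_j\rho_k)^{it}$, where $(\rho_1,\rho_2,\rho_3)=(q^{\mp2},1,q^{\pm2})$. So $h(dz)=\kappa h(zd)$ for all $z$, with $\kappa=q^{\pm4}$. As $dd^*\leq d^*d$, we have $\kappa=q^4$. Since $\gamma^4\alpha^*=q^4\alpha^*\gamma^4$, the state $\varphi\circ\pi$ satisfies the same identity.

Finally, a state $f$ on $\D$ such that $f(dz)=q^4f(zd)$ satisfies, for $m\geq1$,
\[(1-q^{2n+4})f(d^md^{*n})=q^4(1-q^{2n})f(d^{m-1}d^{*(n-1)}).\]
Together with $f(1)=1$ and $f(d^{*n})=\overline{f(d^n)}$, this determines $f$.
\end{proof}

\section{A reflection of $SU_q(3)$ and its von Neumann algebra}
\label{reflect}
In this chapter we define $G_F$ (\ref{defG}), and write each of its representations as a product of three unitaries (\ref{factor}). This splits $L^\infty(G_F)$ as a tensor product of three injective algebras, and shows at the same time that $\widehat{G_F}$ is not amenable (\ref{thinj}).

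\subsection{Definition}
\label{defG}
We denote by $G_F$ the compact quantum group associated by \ref{link} with the unitary fibre functor $E_F\circ\Res$ on $\Rep SU_q(3)$. It is Morita equivalent to $SU_q(3)$. We write $u^V$ for its representation corresponding to $V\in\Rep SU_q(3)$. As $\Res U=y\oplus\mathbf 1$, the representation $u=u^U$ acts on $\C^N\oplus\C$. Its coefficients generate $\O(G_F)$. We put $\chi=\sum_{i=1}^{N+1}u_{ii}$.

We consider $X$, $\L(\ell^2)$ and $\tilde X$ as three commuting subalgebras of
\[M=X\,\bar\otimes\,\L(\ell^2)\,\bar\otimes\,\tilde X.\]

\subsection{Proposition}
\label{factor}
{\it There is a unital $*$-homomorphism $\Pi:\O(G_F)\to M$ such that, for all $V\in\Rep SU_q(3)$,
\[(\id\otimes\Pi)(u^V)=x^{\Res V}\,(\id\otimes\pi)(V)\,\tilde x^{\Res V}.\]
Moreover:
\newline
(i) if $s$, $t$ are spherical vectors of $V$, then $\Pi(E_F(s)^*u^VE_F(t))=\pi(s^*Vt)$;
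\newline
(ii) $(\psi\otimes\varphi\otimes\tilde\psi)\circ\Pi$ is the Haar state of $G_F$.}

\begin{proof}
The three factors are multiplicative families on $\Rep SU_q(3)$, and their coefficients lie in commuting algebras. Their product is therefore a multiplicative family from $E_F\circ\Res$ to itself, and \ref{link} gives $\Pi$. By naturality, $\tilde x^{\Res V}E_F(t)=t$ and $E_F(s)^*x^{\Res V}=s^*$, which proves (i).

Let $V$ be irreducible and non-trivial, and let $s$ be a spherical unit vector of $V$. Decomposing $\Res V$ into irreducible representations, we get, by the definition of the canonical states,
\[(\id\otimes\psi)(x^{\Res V})=E_F(s)s^*,\qquad(\id\otimes\tilde\psi)(\tilde x^{\Res V})=sE_F(s)^*.\]
So the state in (ii), applied to the entries of $u^V$, gives the matrix
\[\varphi(\pi(s^*Vs))\,E_F(s)E_F(s)^*.\]
By \ref{lemHaar}, $\varphi(\pi(s^*Vs))=h(s^*Vs)=0$. This proves (ii).
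\end{proof}

\subsection{Notations}
\label{model}
By \ref{factor}(ii) and \ref{CQG}, $\Pi$ identifies $L^\infty(G_F)$ with a von Neumann subalgebra of $M$. From now on we omit $\Pi$. Thus
\begin{equation}
\label{u}
u=\begin{pmatrix}x&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0&0\\0&\alpha&-q\gamma\\0&\gamma&\alpha^*\end{pmatrix}
\begin{pmatrix}\tilde x&0\\0&1\end{pmatrix},
\end{equation}
which means that, for $1\leq i,j\leq N$,
\begin{equation}
\label{entries}
\begin{aligned}
u_{ij}&=x_{i1}\tilde x_{1j}+x_{i2}\,\alpha\,\tilde x_{2j},&\qquad u_{i,N+1}&=-q\gamma x_{i2},\\
u_{N+1,j}&=\gamma\tilde x_{2j},&u_{N+1,N+1}&=\alpha^*.
\end{aligned}
\end{equation}
The matrix $w=\tilde xx$ is a unitary of size $2$, whose entries commute with $\L(\ell^2)$. As the entries of $x$ commute with those of $\tilde x$, we have
\begin{equation}
\label{chi}
\chi=w_{11}+w_{22}\,\alpha+\alpha^*.
\end{equation}

\subsection{Theorem}
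\label{thinj}
{\it (i) The last column of $u$ generates the von Neumann algebra $X\,\bar\otimes\,\L(\ell^2)$, and
\[L^\infty(G_F)=X\,\bar\otimes\,\L(\ell^2)\,\bar\otimes\,\tilde X.\]
(ii) The von Neumann algebra $L^\infty(G_F)$ is injective.
\newline
(iii) The discrete quantum group $\widehat{G_F}$ is not amenable.}

\begin{proof}
By \eqref{entries}, the last column lies in $X\,\bar\otimes\,\L(\ell^2)$. The von Neumann algebra it generates contains $\alpha$, hence $\L(\ell^2)$. As $\gamma$ is injective, it also contains $x_{i2}$, which is the strong limit of $(\gamma+1/n)^{-1}\gamma x_{i2}$. By \eqref{columns}, it contains $X$. Likewise, the last row generates $\L(\ell^2)\,\bar\otimes\,\tilde X$. This gives (i), and (ii) follows by \ref{leminj}.

By \eqref{chi}, the norm of $\chi$ in $C_r(G_F)$ is at most $3$, whereas $\eps(\chi)=N+1\geq5$. So $\eps$ does not extend to a character of $C_r(G_F)$, which is (iii).
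\end{proof}

\subsection{Proposition}
\label{sub}
{\it The formula $(\id\otimes r)(u)=v\oplus1$ makes $O_F^+$ a quantum subgroup of $G_F$, and $r$ extends to a surjective $*$-homomorphism from $C_r(G_F)$ onto $C_r(O_F^+)$.}

\begin{proof}
Let $(v^W)$ be the multiplicative family of $\O(E_F,E_F)=\O(O_F^+)$. The family $(v^{\Res V})$ defines $r$, which is surjective and preserves the coproducts.

The multiplicative family $(x^W\tilde x^W)$ defines a $*$-homomorphism from $\O(O_F^+)$ into $X\,\bar\otimes\,\tilde X$, whose composition with $\psi\otimes\tilde\psi$ is the Haar state. By \ref{CQG}, the entries of $x\tilde x$ generate a copy of $C_r(O_F^+)$.

Now $\gamma$ is compact, and $\alpha$ is a compact perturbation of the backward shift. So $C^*(\alpha,\gamma)$ has a character $\theta$ with $\theta(\alpha)=1$ and $\theta(\gamma)=0$. The homomorphism $\id\otimes\theta\otimes\id$ is defined on the minimal tensor product $X\otimes C^*(\alpha,\gamma)\otimes\tilde X$, which contains $C_r(G_F)$. By \eqref{u}, it sends $u$ to $x\tilde x\oplus1$.
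\end{proof}

\section{The Haagerup property}
\label{Haagerup}
In this chapter we show that the bound $\|\chi\|\leq3$ holds in every $*$-representation of $\O(G_F)$ in which $\gamma^2=1-\alpha^*\alpha$ is injective (\ref{gap}). States vanishing at infinity give such representations, and so they stay away from the counit (\ref{thH}).

\subsection{Lemma}
\label{gap}
{\it Let $\sigma$ be a unital $*$-representation of $\O(G_F)$ on a Hilbert space. If $\sigma(\gamma^2)$ is injective, then $\|\sigma(\chi)\|\leq3$.}

\begin{proof}
By \eqref{entries} and \eqref{columns}, $\O(G_F)$ contains all the elements $\gamma x_{ik}$ and $\gamma\tilde x_{ki}$. It therefore contains the elements $\gamma^2w_{kl}$. Put $P=\sigma(\gamma^2)$, and let $Z$ be the matrix of size $2$ with entries $\sigma(\gamma^2w_{kl})$. As $w$ is unitary and commutes with $\gamma$, we have $ZZ^*=1\otimes P^2$. So $Z=(1\otimes P)Y$ for some contraction $Y$. Multiplying \eqref{chi} on the left by $\gamma^2$ gives an identity in $\O(G_F)$, to which we apply $\sigma$:
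\[P\sigma(\chi)=Z_{11}+Z_{22}\sigma(\alpha)+P\sigma(\alpha)^*
=P\big(Y_{11}+Y_{22}\sigma(\alpha)+\sigma(\alpha)^*\big).\]
We may cancel $P$. As $\alpha^*$ is an entry of the unitary $u$, $\sigma(\alpha)$ is a contraction, and the result follows.
\end{proof}

\subsection{Theorem}
\label{thH}
{\it (i) Every state $\omega$ on $\O(G_F)$ vanishing at infinity satisfies $|\omega(\chi)|\leq3$.
\newline
(ii) The discrete quantum group $\widehat{G_F}$ does not have the Haagerup property.}

\begin{proof}
Let $\sigma$ be the GNS representation of $\omega$. For fixed representations $V_1$ and $V_2$, a given irreducible representation occurs in $V_1\otimes V\otimes V_2$ for only finitely many irreducible $V$. So all the forms $\omega(a\cdot b)$, with $a,b\in\O(G_F)$, vanish at infinity. By density, so do all the vector states of $\sigma$.

Suppose that $\sigma(\gamma^2)$ kills a unit vector, and let $\theta$ be the corresponding state. Then $\theta((\alpha^*\alpha)^n)=1$ for all $n$. Let $S$ be the finite set of classes of irreducible representations at which $\hat\theta$ has norm $1$.

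By \ref{factor}(i), $\alpha^*=\pi(z_{1,0})$ and $\alpha=\pi(z_{0,1})$ are diagonal coefficients of $G_F$. So $(\alpha^*\alpha)^n=\eta^*u^V\eta$ for some representation $V$ and some unit vector $\eta$. The contraction $\hat\theta(u^V)$ satisfies $\eta^*\hat\theta(u^V)\eta=1$, so it fixes $\eta$, and also each isotypic component of $\eta$. The non-zero components therefore have their type in $S$.

Hence all the powers of $\alpha^*\alpha$ lie in the finite-dimensional space spanned by the coefficients of the representations in $S$. This is impossible, as $\alpha^*\alpha$ has infinite spectrum on $\ell^2$. So $\sigma(\gamma^2)$ is injective, and (i) follows from \ref{gap}. As $\eps(\chi)\geq5$, (i) implies (ii).
\end{proof}

\section{Weak amenability}
\label{weak}
In this chapter we study states which are invariant under conjugation by a unitary matrix (\ref{trace}). Following the method of \cite{O}, we show that weak amenability produces such a state on certain quantum homogeneous spaces (\ref{Ozawa}). We apply this first to $G_F$ (\ref{thW}), and then to arbitrary compact quantum groups (\ref{positive}).

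\subsection{Definition}
Let $B$ be a unital $*$-subalgebra of a von Neumann algebra $A$. Let $a$ be a unitary $n\times p$ matrix over $A$, such that the entries of $a(1\otimes z)a^*$ belong to $B$ for all $z\in B$. A linear form $m$ on $B$ will be called \emph{$a$-invariant} if
\[\sum_jm(a_{ij}\,z\,a_{lj}^*)=\delta_{il}\,m(z)\qquad(z\in B),\]
the left-hand side standing for the value of $m$ on $\sum_ja_{ij}za_{lj}^*$.

\subsection{Lemma}
\label{trace}
{\it Let $a$ be a unitary $n\times p$ matrix over a von Neumann algebra $A$. Suppose that there are numbers $\lambda_i>0$ and $\mu_j>0$ such that $\sum_i\lambda_ia_{ij}a_{ik}^*=\mu_j\delta_{jk}$, and that $A$ has an $a$-invariant state $m$. Then:
\newline
(i) $n\leq p$;
\newline
(ii) if $n=p$, we have $m(a_{ij}z)=m(za_{ij})$ for all $z\in A$.}

\begin{proof}
For $z\in A$, the two hypotheses give successively
\begin{equation}
\label{twisted}
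\mu_j\,m(a_{ij}z)=\sum_l\lambda_l\sum_km\big(a_{ik}(za_{lj})a_{lk}^*\big)=\lambda_i\,m(za_{ij}).
\end{equation}
Put $s_{ij}=m(a_{ij}a_{ij}^*)$ and $t_{ij}=\lambda_i/\mu_j$. By \eqref{twisted}, $m(a_{ij}^*a_{ij})=t_{ij}^{-1}s_{ij}$. The unitarity of $a$ and the first hypothesis now give
\[\sum_js_{ij}=1,\qquad\sum_it_{ij}^{-1}s_{ij}=1,\qquad\sum_it_{ij}s_{ij}=1.\]
Therefore
\[0\leq\sum_{i,j}(t_{ij}+t_{ij}^{-1}-2)s_{ij}=2(p-n),\]
which proves (i). If $n=p$, then, for each pair $(i,j)$, either $t_{ij}=1$ or $s_{ij}=0$. In the first case, (ii) is \eqref{twisted}. In the second, $m(a_{ij}z)=0$ by the Cauchy--Schwarz inequality, and $m(za_{ij})=0$ by \eqref{twisted}.
\end{proof}

\subsection{Notations}
\label{coideal}
Let $G$ be any compact quantum group, and $L$ a quantum subgroup, given by $r:\O(G)\to\O(L)$. We put
\[\O(G/L)=\{z\in\O(G);\ (\id\otimes r)\Delta(z)=z\otimes1\},\]
and write $L^\infty(G/L)$ for its weak closure in $L^\infty(G)$. Let $V$ be a representation of $G$. As $(\id\otimes r)(V)$ is unitary, the maps $z\mapsto\sum_jV_{ij}zV_{lj}^*$ preserve $\O(G/L)$, hence also $L^\infty(G/L)$.

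\subsection{Proposition}
\label{Ozawa}
{\it With the notations of \ref{coideal}, suppose that $r$ extends to a $*$-homomorphism from $C_r(G)$ to $C_r(L)$, and that $\widehat G$ is weakly amenable. Then $L^\infty(G/L)$ has a state which is $V$-invariant for every representation $V$ of $G$.}

\begin{proof}
Write $B=L^\infty(G/L)$. For $\omega\in\F(G)$, consider the normal map of finite rank
\[\Phi_\omega=r\circ(\omega\otimes\id)\Delta:L^\infty(G)\to\O(L)\subset\L(L^2(L)),\]
and put $|\omega|=\|\Phi_\omega\|_{cb}$. For $z\in B$ we have $\Phi_\omega(z)=\omega(z)1$, so $\|\omega_{|B}\|\leq|\omega|$. The hypothesis on $r$ gives $|\omega|\leq\|(\omega\otimes\id)\Delta\|_{cb}$. Hence
\[\Lambda=\liminf_{\omega\in\F(G),\ \omega\to\eps}|\omega|\]
satisfies $1\leq\Lambda<\infty$. Choose a net $(\omega_n)$ in $\F(G)$ with $\omega_n\to\eps$ and $|\omega_n|\to\Lambda$. Taking the hermitian part does not increase $|\cdot|$, so we may suppose that each $\omega_n$ is hermitian. By the factorization theorem for completely bounded maps (\cite{BO}, appendix B), we can write
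\[\Phi_{\omega_n}=S_n^*\sigma_n(\cdot)T_n,\qquad\|S_n\|=|\omega_n|,\qquad\|T_n\|=1,\]
where $\sigma_n$ is a $*$-representation of $L^\infty(G)$.

\smallskip
\emph{First step.} Let $a$ be a diagonal coefficient, say $a=V_{11}$, and put
\[T_n'=\sum_j\sigma_n(V_{1j})\,T_n\,r(V_{1j})^*.\]
This is a contraction, being an entry of a product of three contractive matrices. For $z\in\O(G)$, and then by normality for $z\in L^\infty(G)$, the unitarity of $(\id\otimes r)(V)$ gives
\[S_n^*\sigma_n(z)T_n'=\sum_j\Phi_{\omega_n}(zV_{1j})\,r(V_{1j})^*=\Phi_{\omega_n(\cdot\,a)}(z).\]
The forms $\frac12(\omega_n+\omega_n(\cdot\,a))$ belong to $\F(G)$ and converge to $\eps$. By the definition of $\Lambda$,
\[\Lambda\leq\liminf_n\ \|S_n\|\,\big\|\tfrac12(T_n+T_n')\big\|,\]
so $\|\frac12(T_n+T_n')\|\to1$. By the parallelogram identity, there are unit vectors $\zeta_n\in L^2(L)$ such that $\|(T_n'-T_n)\zeta_n\|\to0$. Putting $\nu_n=\omega_n(\cdot\,a)-\omega_n$, we obtain
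\begin{equation}
\label{small}
\|\Phi_{\nu_n}(z)\zeta_n\|\to0\qquad(z\in L^\infty(G)).
\end{equation}

\smallskip
\emph{Second step.} Let $W$ be a representation of $G$, and $z\in B$. Then
\[\Phi_{\nu_n}(W_{ij}^*z)=\sum_k\nu_n(W_{ik}^*z)\,r(W_{kj})^*;\]
this is clear for $z\in\O(G/L)$, and extends by normality. As $(\id\otimes r)(W)$ is unitary, it follows that
\[\sum_j\|\Phi_{\nu_n}(W_{ij}^*z)\zeta_n\|^2=\sum_k|\nu_n(W_{ik}^*z)|^2.\]
By \eqref{small}, $\nu_n(cz)\to0$ for all $c\in\O(G)$. By linearity in $a$, we get
\[\omega_n(cza)-\eps(a)\,\omega_n(cz)\to0\qquad(a,c\in\O(G),\ z\in B).\]
Taking $c=1$ and passing to adjoints, we also get $\omega_n(cz)-\eps(c)\omega_n(z)\to0$ for all $c\in\O(G)$. Therefore
\begin{equation}
\label{twosided}
\omega_n(cza)-\eps(c)\eps(a)\,\omega_n(z)\to0\qquad(a,c\in\O(G),\ z\in B).
\end{equation}

\smallskip
\emph{Third step.} Let $f\in B^*$ be a weak$^*$ cluster point of the restrictions of the $\omega_n$ to $B$. It is hermitian, $f(1)=1$, and by \eqref{twosided} it is $V$-invariant for every $V$. Let $f=f_+-f_-$ be its Jordan decomposition. For a unit vector $\eta$ of the space of $V$, the map $\Theta(z)=\eta^*V(1\otimes z)V^*\eta$ is unital and positive on $B$. So
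\[f=f_+\circ\Theta-f_-\circ\Theta,\qquad\|f_+\circ\Theta\|+\|f_-\circ\Theta\|=\|f\|.\]
The uniqueness of the Jordan decomposition gives $f_+\circ\Theta=f_+$. By polarization, $f_+$ is $V$-invariant. As $f_+(1)\geq1$, the state $f_+/f_+(1)$ has the required property.
\end{proof}

\subsection{Theorem}
\label{thW}
{\it The discrete quantum group $\widehat{G_F}$ is not weakly amenable.}

\begin{proof}
Suppose that it is. By \ref{sub} and \ref{Ozawa}, $L^\infty(G_F/O_F^+)$ has a $u$-invariant state $m$. As $(\id\otimes r)(u)=v\oplus1$, this algebra contains the last column of $u$, and therefore contains $X$, by \ref{thinj}(i). An element $z$ of $X$ commutes with the entries of the last two factors of \eqref{u}, so
\[u(1\otimes z)u^*=x(1\otimes z)x^*\oplus z.\]
Hence the restriction of $m$ to $X$ is $x$-invariant. By \eqref{conjx}, we may apply \ref{trace}(i) to $x$. It gives $N\leq2$, a contradiction.
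\end{proof}

\subsection{Theorem}
\label{positive}
{\it For any compact quantum group $G$, the following are equivalent:
\newline
(i) $\widehat G$ is amenable;
\newline
(ii) $L^\infty(G)$ is injective, $\widehat G$ is weakly amenable, and $C_r(G)$ has a tracial state.}

\begin{proof}
If (i) holds, $L^\infty(G)$ is injective \cite{BT}, $\widehat G$ is weakly amenable, and the counit is a tracial state on $C_r(G)$.

Suppose (ii), and let $\tau$ be a tracial state on $C_r(G)$. Let $L$ be the quantum subgroup given by the canonical Kac quotient (\cite{S}, appendix A). Its Haar state $h_L$ is a trace, and every tracial state on $\O(G)$ factors through $r:\O(G)\to\O(L)$.

By \ref{CQG}, $(\id\otimes r)\Delta$ extends to a normal homomorphism from $L^\infty(G)$ into $L^\infty(G)\,\bar\otimes\,L^\infty(L)$. So $Q=(\id\otimes h_L\circ r)\Delta$ extends to a normal unital completely positive map from $L^\infty(G)$ into $L^\infty(G/L)$, which preserves $C_r(G)$. As $\tau$ factors through $r$, we have $h_L\circ r=\tau\circ Q$ on $\O(G)$. Thus $h_L\circ r$ is a state on $C_r(G)$, and its GNS representation extends $r$ to a homomorphism from $C_r(G)$ to $C_r(L)$.

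Let $m_0$ be the state given by \ref{Ozawa}, and put $m=m_0\circ Q$. Let $V$ be a representation of $G$. As $L$ is of Kac type, we have, for $b\in\O(L)$,
\[\sum_jh_L\big(r(V_{kj})\,b\,r(V_{lj})^*\big)=h_L\Big(b\sum_jr(V_{lj})^*r(V_{kj})\Big)=\delta_{kl}\,h_L(b).\]
So $Q$ commutes with the maps $z\mapsto\sum_jV_{ij}zV_{lj}^*$, and $m$ is a $V$-invariant state on $L^\infty(G)$. By \eqref{conj} and \ref{trace}(ii), $m(az)=m(za)$ for all $a\in C_r(G)$ and $z\in L^\infty(G)$.

Composing $m$ with a conditional expectation from $\L(L^2(G))$ onto $L^\infty(G)$, we see that the restriction of $m$ to $C_r(G)$ is an amenable trace. By (\cite{BO}, 6.2.7), the form $\mu:a\otimes b\mapsto m(ab)$ is then bounded on the minimal tensor product $C_r(G)\otimes C_r(G)^{op}$.

The unitary antipode $R$ is an isomorphism from $C_r(G)$ onto $C_r(G)^{op}$, so $\mu\circ(\id\otimes R)\Delta$ is bounded on $C_r(G)$. On $\O(G)$, the trace $m$ factors through $r$, and $r$ intertwines $R$ with the antipode of $L$. Hence $\mu\circ(\id\otimes R)\Delta=\eps$, which gives (i).
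\end{proof}

\section{Examples and consequences}
\label{examples}
In this chapter we finish the proof of the theorem stated in \ref{main}, and describe some particular cases.

\subsection{Theorem}
{\it Every compact matrix quantum group $H$ is a quantum subgroup of some $G_F$. In particular, the group algebra of any finitely generated group is a quotient of the Hopf $*$-algebra of a compact matrix quantum group with injective von Neumann algebra.}

\begin{proof}
Let $V$ be a representation of $H$, of dimension $n\geq2$, whose coefficients generate the $*$-algebra $\O(H)$. Choose $F_0\in GL_n(\C)$ such that $F_0\bar VF_0^{-1}$ is unitary, and put
\[W=V\oplus F_0\bar VF_0^{-1},\qquad F=\begin{pmatrix}0&-\bar F_0^{-1}\\F_0&0\end{pmatrix}.\]
Then $F\bar F=-1$ and $WF=F\bar W$. So $H$ is a quantum subgroup of $O_F^+$, hence of $G_F$ by \ref{sub}.
\end{proof}

\subsection{Corollary}
{\it (i) Neither the Haagerup property nor the weak amenability of $\widehat G$ is invariant under Morita equivalence of compact quantum groups $G$.
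\newline
(ii) If $q+q^{-1}\geq4$, the dual of $SU_q(3)$ is not centrally weakly amenable: the forms $\omega_n$ of \ref{approx}(iii) cannot be chosen with $\hat\omega_n(V)$ scalar for all irreducible $V$.}

\begin{proof}
The dual of $SU_q(3)$ is amenable, so (i) follows from \ref{thH} and \ref{thW}.

If $q+q^{-1}\geq4$, choose $p\in(0,1]$ with $2(p+p^{-1})=q+q^{-1}$, and take $F=F_p\oplus F_p$. By \cite{F}, a monoidal equivalence preserves the completely bounded norm of a multiplier which is scalar on each irreducible representation. So (ii) follows from \ref{thW}.
\end{proof}

\subsection{Proposition}
{\it There is a compact matrix quantum group whose von Neumann algebra is an injective factor, and whose dual has none of the three properties of \ref{approx}.}

\begin{proof}
Let $\O(G)$ be the crossed product, by the shift $\beta$, of the algebraic tensor product of copies of $\O(G_F)$ indexed by $\mathbb Z$ \cite{W}. It is generated by the copy of index $0$ and by the group-like unitary $g$ implementing $\beta$. The algebra
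\[L^\infty(G)=\Big(\bigotimes_{\mathbb Z}\,(L^\infty(G_F),h)\Big)\rtimes_\beta\mathbb Z\]
is injective. As $\beta$ is mixing, an element commuting with $g$ has scalar Fourier coefficients $c_n$. If it also commutes with a non-scalar element $a$ of the copy of index $0$, then $c_n(a-\beta^n(a))=0$, so $c_n=0$ for $n\neq0$. Hence $L^\infty(G)$ is a factor. Finally, restricting forms to $\O(G_F)$ shows that each of the three properties would pass from $\widehat G$ to $\widehat{G_F}$.
\end{proof}

\subsection{The case of a unitary matrix $F$}
\label{Kac}
The simplest example is obtained with $N=4$ and the standard symplectic matrix $F$. Then $q=2-\sqrt3$, and $G_F$ is generated by a representation of dimension $5$.

More generally, let $F$ be unitary. Then $O_F^+$ is of Kac type, and is not coamenable. So $C_r(O_F^+)$ has a tracial state, and is not nuclear \cite{R}. By \ref{sub}, $C_r(G_F)$ also has a tracial state and is not nuclear, although its weak closure is injective. This shows that weak amenability cannot be removed from \ref{positive}(ii). It also shows that, for these quantum groups, the C$^*$-algebra does detect the lack of amenability. Whether nuclearity of $C_r(G)$ implies the amenability of $\widehat G$ for every compact quantum group $G$ is a question we leave open.

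\end{document}
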